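\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Symplectic isotopy classes of complex branch curves in $\CP^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the branch curves of high degree generic projections of projective surfaces are symplectically isotopic. Two polarized surfaces $(X,L)$ and $(X',L')$ are symplectomorphic if and only if the cuspidal plane curves obtained from $L^k$ and $L'^k$ are symplectically isotopic for all $k$ outside a set of density zero. Earlier work connected these curves only through curves with negative nodes. It follows that braid monodromy, in these degrees, records exactly the symplectomorphism type of a surface. As a corollary, there are irreducible complex curves with only nodes and cusps that are symplectically isotopic but not equisingularly deformation equivalent. The branch curves of the two families of Horikawa surfaces with $K^2=16$ are examples.
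\end{abstract}

\maketitle

\section{Introduction}

A diagram of a complex curve forgets the equation of the curve, and it is natural to ask how much geometry survives. For smooth curves in $\CP^2$, very little is lost. Zupan proved that a genus-minimizing surface of positive genus is isotopic to a complex curve exactly when it has a hexagonal lattice diagram, and he used this to restate the symplectic isotopy problem combinatorially~\cite{Zu}. He also asked what becomes of the correspondence for singular curves.

For singular curves, the symplectic isotopy problem has two halves. Is a given symplectic curve isotopic to a complex one? Are two symplectically isotopic complex curves deformations of each other? Moishezon showed that the first question has a negative answer for curves with nodes and cusps~\cite{Mo94}. We study the second, for the curves that tie the problem to 4-manifold topology: branch curves.

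A \emph{polarized surface} $(X,L)$ is a smooth connected complex projective surface with an ample line bundle. It carries a K\"ahler form in the class $c_1(L)$, unique up to isotopy. Two polarized surfaces are \emph{symplectomorphic} if a symplectomorphism of these forms matches the integral classes $c_1(L)$ and $c_1(L')$. For large $k$, three general sections of $L^k$ define a covering $X\to\CP^2$ branched over an irreducible curve $D_k$ with only nodes and cusps. Moishezon and Teicher proposed using the braid monodromy of $D_k$ to tell apart the components of the moduli space of surfaces (see~\cite{Mo81,KT}). We identify what it detects.

\begin{theorem}\label{thm:main1}
Let $(X,L)$ and $(X',L')$ be polarized surfaces, with branch curves $D_k$ and $D'_k$. The following are equivalent:
\begin{enumerate}
\item $(X,L)$ and $(X',L')$ are symplectomorphic.
\item $D_k$ and $D_k'$ are symplectically isotopic for all $k$ outside a set of density zero.
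\item $D_k$ and $D_k'$ have the same braid monodromy type for some $k\geq 4$ such that $L^k$ and $L'^k$ are very ample and $k$ is prime to the order of the torsion of $H^2(X;\Z)$.
\end{enumerate}
\end{theorem}

The implications $(2)\Rightarrow(3)\Rightarrow(1)$ follow from known results. The new one is $(1)\Rightarrow(2)$. Auroux and Katzarkov proved that, for large $k$, condition (1) makes $D_k$ and $D_k'$ isotopic \emph{up to creating and cancelling pairs of nodes of opposite signs}~\cite{Au00,AK00}. These moves are not harmless. Kulikov constructed isotopic coverings whose branch curves have no negative nodes and yet have different braid monodromy types~\cite[Theorem 7.7]{Ku03}. Because of the same moves, the symplectic invariants of~\cite{ADKY} use only a quotient of $\pi_1(\CP^2-D_k)$. It thus remained possible that the curve $D_k$ itself saw more than the symplectic structure. We rule this out with the next theorem.

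\begin{theorem}\label{thm:support}
Suppose that $|L|$ and $|L'|$ contain Lefschetz pencils that are smoothly isomorphic. Then $D_n$ and $D'_n$ are symplectically isotopic for all sufficiently large $n$.
\end{theorem}

As a consequence, the second half of the isotopy problem fails as well.

\begin{corollary}\label{cor:def}
Let $X$ and $X'$ be surfaces with ample canonical bundles such that $(X,K_X)$ and $(X',K_{X'})$ are symplectomorphic but $X$ and $X'$ are not deformation equivalent. For all $k$ outside a set of density zero, the curves $D_k$ and $D_k'$ are symplectically isotopic, but they lie in different connected components of the space of complex plane curves with their degree and their numbers of nodes and cusps.
\end{corollary}

Such pairs exist. Catanese showed that Manetti's surfaces provide them~\cite{Ma,Ca09}. Akhmedov, Auroux, and Katzarkov recently showed that the two deformation types of Horikawa surfaces with $K^2=16$ and $p_g=10$ do too~\cite{Ho,AAK}, so for almost every $k$, braid monodromy cannot separate this classical pair. By~\cite[Theorem 1.2]{LMS}, the curves $D_k$ and $D'_k$ can moreover be isotoped to one surface in singular bridge position. In contrast with the smooth case in~\cite{Zu}, a bridge trisection of a singular complex curve therefore does not determine its deformation class.

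Kharlamov and Kulikov found cuspidal curves that are diffeomorphic and not deformation equivalent, but those are not isotopic~\cite{KK01}. A smooth version of Corollary~\ref{cor:def} for Manetti's surfaces is stated in the preprint~\cite[Corollary 4.1]{Ca02}; it does not appear in the published successor~\cite{Ca09}. We do not know whether the exceptional set in Theorem~\ref{thm:main1} is finite, and we obtain no effective bound on $k$.

The proof builds a path of curves that are complex near all of their singular points, so that no negative node can occur. Several of its ideas have precedents. Negative factors are traded for full twists in~\cite{KK03,Au05}, holomorphic approximation is used to realize braids in~\cite{Ru}, curves are squeezed to make them symplectic in~\cite{AK00}, and the degree of a covering is raised by composition in~\cite{AK08}. In~\cite{KK03,Au05} the extra twists are supplied by fiber sums, which change the 4-manifold. Here we pay for them by raising the order of the poles at the base points of a pencil, which changes only the power of $L$.

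\subsection{Layout of the paper}
Section~\ref{sec:prelim} contains definitions and joins two isomorphic pencils by a path of families of curves. In Section~\ref{sec:tools}, we construct a function on the fibers along this path whose critical values degenerate only where everything is holomorphic. In Section~\ref{sec:plane}, we turn these critical values into plane curves and prove Theorem~\ref{thm:support}. Section~\ref{sec:symp} deduces Theorem~\ref{thm:main1} and Corollary~\ref{cor:def}, and Section~\ref{sec:questions} lists some questions. Routine dimension counts are collected in an Appendix in Section~\ref{sec:appendix}.

\section{Preliminaries and families of curves}\label{sec:prelim}

Let $S=\CP^1$, with homogeneous coordinates $[x:y]$ and affine coordinates $t=y/x$ and $s=x/y$. The point $s=0$ is called $\infty$. For a bundle $V$ we write $V(n)=V\otimes\Oo_S(n)$. Let $I=[0,1]$, with coordinate $\tau$. For $G\subset S\times I$, we write $G_\tau\subset S$ for the slice at $\tau$. On $S\times I$, \emph{holomorphic} means holomorphic in the $S$ direction and smooth in $\tau$.

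\subsection{Generic maps and cuspidal curves}
A holomorphic map between complex surfaces is \emph{generic} on a set $\Omega$ if
\begin{enumerate}
\item each critical point in $\Omega$ is a fold $(u,v)\mapsto(u,v^2)$ or a cusp $(u,v)\mapsto(u,v^3+uv)$, and
\item distinct critical points in $\Omega$ have distinct images, apart from pairs of folds whose curves of critical values cross transversely.
\end{enumerate}
The \emph{branch curve}, or set of critical values, then has only nodes and ordinary cusps. These singularities are stable. In a smooth family of generic maps they move smoothly, and their number can change only across the boundary of $\Omega$.

If $L^k$ is very ample, the triples of sections that define a generic map $X\to\CP^2$ form a nonempty Zariski open set~\cite{CF}. Hence $D_k$ is well defined up to equisingular deformation.

A \emph{symplectic cuspidal curve} in $\CP^2$ is a compact set that is a complex curve with a node or an ordinary cusp near each of finitely many points, and is an embedded symplectic surface elsewhere. A \emph{symplectic isotopy} is a smooth equisingular family of such curves. Symplectically isotopic curves have the same braid monodromy type, and curves with the same braid monodromy type are isotopic through symplectic curves with nodes and cusps~\cite[Proposition 4.2]{KK03}. This is all we need to know about braid monodromy.

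\subsection{Lefschetz pencils}
A \emph{Lefschetz pencil} in $|L|$ is a pencil with $N=L^2$ transverse base points whose members are irreducible, have genus at least two, and have at most one node. A general pencil in $|L^k|$ is Lefschetz when $k$ is large. Blowing up the base points gives a fibration $p:M\to S$ with exceptional sections $E_1,\dots,E_N$, and $L$ pulls back to $\Oo(\sum E_i)\otimes p^*\Oo(1)$. Two pencils are \emph{isomorphic} if orientation-preserving diffeomorphisms of the total spaces and of the bases identify the fibrations and their sections.

\begin{theorem}[Donaldson]\label{thm:don}
If $(X,L)$ and $(X',L')$ are symplectomorphic, then for all sufficiently large $k$, general pencils in $|L^k|$ and $|L'^k|$ are isomorphic.
\end{theorem}

This is the asymptotic uniqueness theorem of~\cite{Do99}; see also~\cite{AK00,Au06}. It applies to algebraic pencils because Donaldson's sections can be taken holomorphic on a K\"ahler manifold~\cite{Do96}, and because all Lefschetz pencils in one linear system are isomorphic.

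A \emph{family} over $S$ or $S\times I$ is a smooth map to the moduli stack of stable $N$-pointed curves. That is, it is locally pulled back by a smooth map from a holomorphic family of such curves. It is \emph{holomorphic} over an open set if these local maps can be chosen holomorphic there.

Until the end of Section~\ref{sec:plane}, we fix polarized surfaces $(X_e,L_e)$, for $e=0,1$, with isomorphic Lefschetz pencils $p_e:M_e\to S$.

\begin{lemma}\label{lem:path}
There is a family over $S\times I$ with the following properties:
\begin{enumerate}
\item For $\tau$ near $e\in\{0,1\}$, its restriction to $S\times\{\tau\}$ is $p_e$.
\item The singular fibers lie over finitely many disjoint smooth graphs over $I$, called the \emph{critical paths}. Near these the family is holomorphic, and each singular fiber is irreducible with one node, which is smoothed to first order in the $S$ direction.
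\end{enumerate}
\end{lemma}

\begin{proof}
The isomorphism covers an orientation-preserving diffeomorphism of $S$. We may assume that this diffeomorphism, and an isotopy from it to the identity, are holomorphic near the preimages of the critical values of $p_1$. Pull back $p_1$ along the isotopy. It remains to join two families over $S$ that are holomorphic near the same set of critical values and have the same monodromy in the mapping class group of the $N$-pointed fiber. Away from the critical values, these are two sections of a single flat bundle whose fiber is the Teichm\"uller space $\mathcal T$.

Consider a critical value, and let $T$ be the Dehn twist about its vanishing cycle. The quotient $\mathcal T/\langle T\rangle$ is the complement of a smooth connected divisor in a complex manifold that carries a family of stable curves. The divisor parametrizes the curves in which the vanishing cycle has been pinched (see~\cite[Chapter XV]{ACG} or~\cite{HK}). Near the critical value, each of our families is induced by a holomorphic disk transverse to this divisor. Since the divisor is connected, the two germs are joined by a path of such germs.

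This path lifts to a path of local sections of the flat bundle, from the first section to the image of the second under a power of $T$. Rotating the second disk through the appropriate number of full turns corrects the endpoint. We have now joined the two sections near every critical value, and the homotopy extends over the rest of $S$ because $\mathcal T$ is contractible.
\end{proof}

We call a section of a bundle over $S\times I$ \emph{algebraic at the ends} if, for $\tau$ near $0$ and near $1$, it is independent of $\tau$ and holomorphic on all of $S$.

\subsection{Functions on the fibers}
For a fiber $F$ of the family, let $B\subset F$ be the sum of the marked points. Each $B$ is ample and $S\times I$ is compact. We can therefore fix $m\geq 3$ such that, for all $j\geq m-1$,
\begin{enumerate}
\item[(a)] $H^1(F,\Oo(jB)\otimes\mathcal I_Z)=0$ for every fiber $F$ and every subscheme $Z\subset F$ of length at most $12$, including the empty one, and
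\item[(b)] $H^1(X_e,L_e^j)=0$, and sections of $L_e^j$ realize arbitrary 3-jets at any three points of $X_e$.
\end{enumerate}
For these $j$, the spaces $H^0(F,\Oo(jB))$ form a vector bundle $\E_j$ over $S\times I$. Let $\nu_i$ be the tangent line to the fiber at the $i$th marked point, a line bundle of degree $-1$ on $S$. Taking \emph{leading coefficients} at the poles gives exact sequences
\begin{equation}\label{eq:seq}
0\to\E_j(n)\to\E_{j+1}(n)\to\bigoplus_{i=1}^N\nu_i^{j+1}(n)\to 0.
\end{equation}
All of these bundles are holomorphic wherever the family is.

At $\tau=e$, holomorphic sections of $\E_j(j)$ are the same as sections of $L_e^j$ on $X_e$. By (b) and the Leray spectral sequence, $H^1(S,\E_j(j))=0$ there. Since bundles on $S$ split, at both ends we have
\begin{equation}\label{eq:van}
H^1(S,\E_j(n))=0\ \text{ for } m-1\leq j\leq n,
\end{equation}
and $\E_{m-1}(m)$ is globally generated.

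An element $w$ of $\E_j(n)$ is a meromorphic function on a fiber $F$, with values in a line. We call $w$ \emph{ordinary} if
\begin{enumerate}
\item it has a pole of order exactly $j$ at every marked point,
\item its other critical points on the smooth part of $F$ are nondegenerate and have distinct values, and
\item if $F$ has a node, then $dw$ is nonzero on both branches there, and the value at the node differs from the values in (2).
\end{enumerate}
This property is unchanged by nonzero scalars. When $F$ is smooth, we say that $w$ has a \emph{simple degeneration} if it fails to be ordinary only because of one pair of equal critical values, or only because of one double zero of $dw$.

\begin{lemma}\label{lem:disc}
For $j\geq m$, the ordinary elements are open in the total space of $\E_j(n)$. Moreover, among elements with prescribed nonzero leading coefficients:
\begin{enumerate}
\item Over smooth fibers, the simple degenerations form a submanifold of real codimension two, transverse to the fibers of the bundle, and no other non-ordinary elements lie near it.
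\item The remaining non-ordinary elements over smooth fibers have real codimension at least four.
\item On a nodal fiber, the non-ordinary elements lie in a proper algebraic subset.
\end{enumerate}
Statement (1) also holds without prescribing the leading coefficients.
\end{lemma}

The proof is in Section~\ref{sec:appendix}.

\section{Tools for avoiding negative nodes}\label{sec:tools}

The critical values of a section of $\E_j(j)$ trace out a curve in the total space of $\Oo(j)$ for each $\tau$. Simple degenerations give the nodes and cusps of this curve. For a merely smooth section, they can have either sign. The goal of this section is to confine them to a region where everything is holomorphic.

\begin{proposition}\label{prop:main}
The family in Lemma~\ref{lem:path} can be chosen, together with compact sets $K$ and $U$ that cover $S\times I$, so that it is holomorphic near $K$, its fibers over $U$ are smooth, and $K$ misses $\{\infty\}\times I$. Moreover, for every sufficiently large $n$ there is a section $w$ of $\E_n(n)$ such that
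\begin{enumerate}
\item $w$ is algebraic at the ends and holomorphic near $K$,
\item the leading coefficients of $w$ vanish nowhere,
\item $w$ is ordinary over $U$, and
\item for each $\tau$, the map $(p,w)$ from the complement of the marked sections to the total space of $\Oo(n)$ is generic over $K_\tau$. Here $p$ is the projection of the family to $S$.
\end{enumerate}
\end{proposition}

\subsection{Localizing the degenerations}

\begin{lemma}\label{lem:local}
The family in Lemma~\ref{lem:path} can be chosen so that there are a section $w^0$ of $\E_m(m)$, algebraic at the ends, and continuous paths $t_1,\dots,t_d:I\to\C$, constant near the ends, with the following property. If $G$ is the union of the graphs of the $t_a$, then $G$ contains the critical paths, $w^0$ is ordinary off $G$, and the family is holomorphic near $G$.
\end{lemma}

\begin{proof}
The bundles $\nu_i(1)$ have degree zero, and every map $S\to\C^*$ is null-homotopic. So they have nowhere zero sections $\iota_i$ that are algebraic at the ends. Consider sections of $\E_m(m)$ that have leading coefficients $\iota_i^m$ and are algebraic at the ends. They exist by~\eqref{eq:van}, and at each end they can be varied by sections of the globally generated bundle $\E_{m-1}(m)$.

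By Sard's theorem and Lemma~\ref{lem:disc}, a generic such section $w^0$ is ordinary along the critical paths. The set $\Gamma$ where it is not ordinary is a compact 1-manifold of simple degenerations, on which $\tau$ has finitely many critical points. Choose the coordinates on $S$ so that $\Gamma$ and the critical paths miss $\{\infty\}\times I$.

Cut $\Gamma$ at the critical points of $\tau$. Each resulting arc is a graph over a subinterval of $I$. Extend it to a continuous graph over $I$ that is constant near the ends and misses the critical paths and $\{\infty\}\times I$. Let $G'$ be the union of these graphs, and let $G$ be the union of $G'$ and the critical paths. We add one arbitrary graph to $G'$ if needed to make $G$ nonempty.

We now make the family holomorphic near $G'$. Fix a small $\delta>0$. For each $\tau_0$, choose a smooth map $\eta^{\tau_0}:\C\to\C$ that is $\delta$-close to the identity, equals the identity outside the $\delta$-neighborhood of the finite set $G'_{\tau_0}$, and is locally constant near $G'_{\tau_0}$. It is then locally constant near $G'_\tau$ for all $\tau$ near $\tau_0$. Combine finitely many of these maps linearly, using a partition of unity on $I$. On two small end intervals, over which the family is $p_0$ or $p_1$, use the identity map instead.

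The resulting maps $\eta_\tau$ extend to $S$, are $\delta$-close to the identity, and equal the identity near the critical paths and for $\tau$ near $0$ and $1$. Near $G'$, the map $\eta_\tau$ is locally constant outside the end intervals and holomorphic within them. Hence the pullback of the family by $\eta$ is holomorphic near $G$. For small $\delta$ it still satisfies Lemma~\ref{lem:path}, and since it has no new fibers it still satisfies (a).

Finally, we carry $w^0$ over to the new family. By Lemma~\ref{lem:disc}, near the compact image of $w^0$ the non-ordinary elements form a submanifold of $\E_m(m)$ transverse to the fibers. Choose a nonlinear connection near this image whose horizontal spaces are tangent to that submanifold. Transport $w^0(t,\tau)$ along the segment from $t$ to $\eta_\tau(t)$. For small $\delta$, this gives a section of $\eta^*\E_m\otimes\eta^*\Oo(m)$ that fails to be ordinary exactly on $\Gamma$. Identify $\eta^*\Oo(m)$ with $\Oo(m)$ by linear parallel transport along the same segments. Nothing has changed near the ends.
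\end{proof}

We keep this family from now on. Choose nowhere zero sections $\iota_i$ of its bundles $\nu_i(1)$ that are algebraic at the ends. We can make them holomorphic near $G$ by a $C^0$-small change: approximate them near each finite set $G_\tau$ by holomorphic sections, and patch with a partition of unity in $\tau$.

Fix a small $\rho>0$, and replace the paths $t_a$ by smooth paths within $\rho/2$ of them, still constant near the ends. Define
\[
K=\{(t,\tau):\min_a|t-t_a(\tau)|\leq\rho\},\qquad U=\{(t,\tau):\min_a|t-t_a(\tau)|\geq\rho\},
\]
where $U$ includes $\{\infty\}\times I$. Over $U$, the fibers are smooth and $w^0$ is ordinary.

If $\rho$ is small enough, $I$ is covered by finitely many intervals $I_l$ with the following property. There is a finite disjoint union of open disks $O_l\subset\C$, containing $K_\tau$ for all $\tau\in I_l$, such that over $O_l\times I_l$ the $\iota_i$ are holomorphic and the family is pulled back holomorphically from families over polydisks. Over $O_l\times I_l$, therefore, every $\E_j$ is holomorphically trivial and every sequence~\eqref{eq:seq} splits holomorphically.

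Call a section \emph{adapted} if it is algebraic at the ends and holomorphic near $K$. Holomorphicity is preserved by linear combinations whose coefficients depend only on $\tau$. So we may construct adapted sections over small intervals of $\tau$ and patch them, provided we use globally holomorphic sections near the ends. Put
\[
q=\prod_{a=1}^d\bigl(y-t_a(\tau)x\bigr),\qquad \ell=y-t_1(\tau)x.
\]
These are adapted sections of $\Oo(d)$ and $\Oo(1)$ that do not vanish on $U$.

\subsection{Twisting}

\begin{lemma}\label{lem:twist}
For all sufficiently large $n$, there is an adapted section of $\E_m(n)$ that is ordinary over $U$.
\end{lemma}

\begin{proof}
Choose $\delta>0$ so that any section $\delta$-close to $w^0$ over $U$ is ordinary there. Fix $\tau_0\in I_l$, and regard $w^0$ as a vector-valued function on $O_l$. The set $C=(K\cap U)_{\tau_0}$ lies in a finite union of circles, so it has zero area. By the Hartogs--Rosenthal theorem~\cite[Chapter II]{Ga}, $w^0$ is a uniform limit on $C$ of rational functions with poles off $C$.

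A pole in $K_{\tau_0}-C$ lies in one of the open disks $|t-t_a(\tau_0)|<\rho$. These disks are connected and miss $C$, so by Runge's argument the pole can be pushed to the center of its disk. Thus there are an integer $\mu$ and a vector-valued function $h$, holomorphic near $K_{\tau_0}$, such that
\begin{equation}\label{eq:runge}
\|h/q^\mu-w^0\|<\delta
\end{equation}
on $C$. The same $h$ satisfies~\eqref{eq:runge} on $(K\cap U)_\tau$ for all $\tau$ near $\tau_0$. Near the ends we take $h=q^\mu w^0$.

Finitely many such intervals cover $I$, and multiplying by powers of $q$ lets us use one value of $\mu$ for all of them. Since~\eqref{eq:runge} is a convex condition, patching gives a section $h$ of $\E_m(m+\mu d)$, defined and holomorphic near $K$, that satisfies~\eqref{eq:runge} on $K\cap U$. The inequality persists on $V\cap U$ for some neighborhood $V$ of $K$.

Let $\chi$ be a cutoff function supported in $V$ and equal to $1$ near $K$. Then
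\[
\chi h+(1-\chi)q^\mu w^0
\]
is adapted. Over $U$, it is $q^\mu$ times a section $\delta$-close to $w^0$, so it is ordinary. Multiplying by powers of $\ell$ gives the required section for every $n\geq m+\mu d$.
\end{proof}

\subsection{Raising the poles}
The leading coefficients of the section just constructed are sections of line bundles of degree $n-m$, so they must vanish somewhere. We repair this by raising the order of the poles, one step at a time.

\begin{lemma}\label{lem:raise}
Let $m\leq j<n$. If $\E_j(n)$ has an adapted section that is ordinary over $U$, then so does $\E_{j+1}(n)$. The leading coefficients of the new section can be taken to be nonzero constant multiples of $\iota_i^{j+1}\ell^{n-j-1}$.
\end{lemma}

\begin{proof}
Let $w$ be the given section, with leading coefficients $w_i$. Put $u_i=\lambda_i\iota_i^{j+1}\ell^{n-j-1}$, where the $\lambda_i$ are positive constants. Neither $w_i$ nor $u_i$ vanishes on $U$, and $w_i^{j+1}/u_i^j$ is a section of $\Oo(n)$ there. Since $U$ is compact, we can choose the $\lambda_i$ so that these $N$ sections have pairwise distinct norms at every point of $U$.

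There is an adapted section $u$ of $\E_{j+1}(n)$ with leading coefficients $u_i$. Indeed, such a lift exists over each $I_l$ because~\eqref{eq:seq} splits holomorphically over $O_l$, a globally holomorphic lift exists at each end by~\eqref{eq:van}, and lifts can be patched. We claim that $w+\eps u$ is ordinary over $U$ for small $\eps>0$.

Fix a fiber over $U$. The differential of $w+\eps u$ has $N$ more poles than that of $w$, counted with multiplicity, so it has $N$ more zeros. The critical points of $w$ persist, remain nondegenerate, and have distinct bounded values. To locate the others, take a coordinate $z$ centered at the $i$th marked point and substitute $z=\eps\zeta$. As $\eps\to0$,
\[
\eps^j(w+\eps u)\longrightarrow w_i\zeta^{-j}+u_i\zeta^{-j-1}
\]
uniformly on compact subsets of $\C^*$. The limit has exactly one critical point, at $\zeta=-(j+1)u_i/(jw_i)$, and it is nondegenerate. So $w+\eps u$ has a nondegenerate critical point near the $i$th marked point, with value
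\[
\eps^{-j}\left(\frac{(-j)^j}{(j+1)^{j+1}}\cdot\frac{w_i^{j+1}}{u_i^j}+o(1)\right).
\]
These $N$ points account for all of the new critical points. Their values are distinct by the choice of the $\lambda_i$, and they are larger than all of the old values. The estimates are uniform over $U$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Apply Lemma~\ref{lem:twist}, and then Lemma~\ref{lem:raise} for $j=m,\dots,n-1$. The result is an adapted section $w$ of $\E_n(n)$ that is ordinary over $U$. Its leading coefficients are constant multiples of $\iota_i^n$, so they vanish nowhere. Thus (1), (2), and (3) hold, and they continue to hold after adding a small adapted section.

To arrange (4), take a holomorphic frame of $\E_n(n)$ over each $O_l\times I_l$, multiply it by polynomials in $t$ of degree at most three, and cut off away from $K$. On the end intervals, take $H^0(X_e,L_e^n)$ instead. Multiplying by a partition of unity in $\tau$, we obtain a finite-dimensional space of adapted sections. By (a) and (b), it surjects onto each fiber of $\E_n(n)$ over $K$, and it realizes arbitrary 3-jets at any three unmarked points of a smooth fiber over $K$.

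By Lemmas~\ref{lem:disc}(3) and~\ref{lem:gp}, adding almost any small element of this space makes $w$ ordinary along the critical paths and makes $(p,w)$ generic over the smooth fibers in $K$, for all $\tau$ at once. It remains to check the nodes. There $p=uv$ and $w=w(0)+\alpha u+\beta v+\cdots$ in local coordinates, with $\alpha\beta\neq0$. The critical curve of $(p,w)$ is $\alpha u-\beta v+\cdots=0$, which is transverse to the kernel of the differential. So the node is a fold, and its value differs from the other critical values in its fiber.
\end{proof}

\section{Isomorphic pencils determine isotopic branch curves}\label{sec:plane}

Fix $n\geq m+12$ and a section $w$ as in Proposition~\ref{prop:main}. Let $Y$ be the weighted projective plane with coordinates $[x:y:w]$ of weights $(1,1,n)$. The complement of the vertex $[0:0:1]$ is the total space of $\Oo(n)$, which we give the norm
\[
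\|w\|=|w|/(|x|^2+|y|^2)^{n/2}.
\]
We set $\|w\|=\infty$ at the vertex.

Let $\Delta_\tau\subset\Oo(n)$ be the set of critical values of $(p,w)$ at time $\tau$. Over $U_\tau$ it is locally a union of disjoint smooth graphs, and near $K_\tau$ it is a complex curve with only nodes and cusps. The curves $\Delta_\tau$ form an equisingular family, and $\Delta_e$ is the branch curve of the algebraic map $[x:y:w]:X_e\to Y$.

We will push these curves into $\CP^2$ by a finite map. The composite covering is not generic, so it has to be perturbed holomorphically. To make room for this, we first supply an algebraic model near the fiber over $\infty$.

\subsection{Algebraic models}
Choose $r>0$ so that $\{|s|\leq5r\}\times I$ misses $K$. Over this disk, $\Delta_\tau$ consists of disjoint graphs $w=c_j(s,\tau)y^n$. Let $\chi$ be a cutoff function equal to $0$ on $[0,4r]$ and to $1$ near $5r$. For $\lambda\in[0,1]$, define $\Delta_{\tau,\lambda}$ by replacing the functions $c_j(s,\tau)$ with
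\[
c_j\bigl((\lambda+(1-\lambda)\chi(|s|))s,\ \tau\bigr).
\]
The graphs stay disjoint. We let $\kappa=(\tau,\lambda)$ run along the broken path $\Lambda$ with vertices
\[
(0,1),\quad(0,0),\quad(1,0),\quad(1,1).
\]
Then $\Delta_\kappa$ moves from $\Delta_0$ to $\Delta_1$. Over $|s|\leq4r$, it always consists of holomorphic graphs, which we denote by $w=c_{j,\kappa}(s)y^n$.

For each $\kappa\in\Lambda$, we define a smooth complex surface $Z_\kappa$ with a line bundle $\mathcal L$, sections $\xi$ and $y$ of $\mathcal L$, and a section $w$ of $\mathcal L^n$.

On the middle segment, let $F$ be the fiber over $(\infty,\tau)$, and let $Z_\kappa$ be the total space of $\Oo(B)\to F$. Here $\mathcal L$ is the pullback of $\Oo(B)$, and $\xi$ is the tautological section. The section $y$ is the canonical section vanishing on $B$, and $w$ is the restriction of our section to $F$.

On the two outer segments, $x$ and $y$ are the sections of $L_e$ that span the pencil, and we set
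\[
Z_{e,\lambda}=\{(z,\xi)\in L_e : x(z)=\lambda\xi\},
\]
with $\mathcal L$, $y$, and $w$ pulled back from $X_e$. This is the deformation to the normal cone of the smooth curve $\{x=0\}$. For $\lambda>0$ it is a copy of $X_e$ on which $\xi=x/\lambda$. For $\lambda=0$ it agrees with the previous definition.

Let $g_\kappa=[\xi:y:w]:Z_\kappa\to Y$. For $\lambda>0$, its branch curve in $\Oo(n)$ is obtained from $\Delta_e$ by rescaling $x$ by $1/\lambda$, which does not increase $\|w\|$. For $\lambda=0$, its branch curve lies in the union of the sections $w=c_j(0,\tau)y^n$. In both cases the branch curve agrees with $\Delta_\kappa$ over $|s|\leq4r$. Fix $R$ so that all of these branch curves, and all $\Delta_\kappa$, lie in $\{\|w\|<R\}$. Put
\[
\Omega_\kappa=g_\kappa^{-1}\bigl(\{|s|\leq4r\}\cup\{\|w\|\geq R\}\bigr).
\]
The union of the sets $\Omega_\kappa$ is compact, because $g_\kappa\to[1:0:0]$ as $\xi$ tends to infinity.

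\begin{lemma}\label{lem:jets}
There is a finite-dimensional space $\mathcal A$ of holomorphic sections of $\mathcal L^n$ on the surfaces $Z_\kappa$, varying piecewise smoothly with $\kappa$, that realizes arbitrary 3-jets at any three points of each $Z_\kappa$.
\end{lemma}

\begin{proof}
On the middle segment, use the sections $\xi^kb$ with $0\leq k\leq11$ and $b\in H^0(F,\Oo((n-k)B))$. By (a), the coefficients $b$ have arbitrary 3-jets at any three points of $F$. Hermite interpolation in $\xi$ then gives arbitrary 3-jets at any three points of $Z_\kappa$.

On the outer segments and near the corners of $\Lambda$, use $\xi^kb$ with $b\in H^0(X_e,L_e^{n-k})$. For $\lambda>0$, the sections with $k=0$ suffice by (b). For $\lambda=0$, we recover all of the previous sections, since $H^1(X_e,L_e^{n-k-1})=0$. Multiply these families by a partition of unity on $\Lambda$ and take their direct sum.
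\end{proof}

\subsection{Mapping to the plane}
Choose general binary forms $P$, $Q$, and $\sigma$ of degree $n$. Then $P$ and $Q$ have no common zero, and $\gamma=[P:Q:\sigma]$ is an immersion of $S$ onto a nodal rational curve. Let $\Theta\subset S$ be the finite set consisting of the preimages of the nodes and the full preimage under $P/Q$ of its critical values. After composing the forms with a M\"obius transformation, we may assume that $\Theta\subset\{|s|<r\}$. For $\eps>0$, define
\[
\phi:Y\to\CP^2,\qquad \phi[x:y:w]=[P:Q:\sigma+\eps w].
\]
Away from the vertex, $\phi$ is a local biholomorphism except along the fibers over the critical points of $P/Q$. We call these the \emph{special fibers}. Let $\mathcal N=\{|s|\geq r,\ \|w\|\leq R\}$.

\begin{lemma}\label{lem:tube}
If $\eps$ is small enough, then
\begin{enumerate}
\item no point of $\mathcal N$ has the same image under $\phi$ as another point of $\{\|w\|\leq R\}$, or as a point of a special fiber, and
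\item for all $\kappa$, the curve $\phi(\Delta_\kappa\cap\mathcal N)$ is complex near its singular points and symplectic elsewhere.
\end{enumerate}
\end{lemma}

\begin{proof}
The statement about special fibers follows from the definition of $\Theta$. Suppose the rest of (1) fails along a sequence $\eps\to0$. Passing to a subsequence, the projections of the two points to $S$ converge to points $t$ and $t'$ with $t\notin\Theta$ and $\gamma(t)=\gamma(t')$. Hence $t=t'$. Since $P/Q$ is injective near $t$, the two points eventually lie in the same fiber of $\Oo(n)$. But $\phi$ is injective on each fiber, a contradiction.

For (2), the image is complex over a neighborhood of $K_\tau$, where all of the singular points lie. Over $U_\tau$, it consists locally of images of graphs. As $\eps\to0$, these converge in $C^1$ to the holomorphic immersion $\gamma$, uniformly in $\kappa$. So they are symplectic for small $\eps$.
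\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
Fix $\eps$ as in Lemma~\ref{lem:tube}. For small $a=(a_0,a_1,a_2)\in\mathcal A^3$, define holomorphic maps near $\Omega_\kappa$ by
\[
f_{\kappa,a}=\bigl[P(\xi,y)+a_0:Q(\xi,y)+a_1:\sigma(\xi,y)+\eps w+a_2\bigr].
\]
By Lemmas~\ref{lem:jets} and~\ref{lem:gp}, there are arbitrarily small $a$ such that $f_{\kappa,a}$ is generic on $\Omega_\kappa$ for every $\kappa\in\Lambda$. Fix such an $a$.

The critical set of $f_{\kappa,0}=\phi\circ g_\kappa$ in $\Omega_\kappa$ has two parts. The first is the closure of the preimage of the special fibers, a compact curve in the interior of $\Omega_\kappa$. The second consists of the disks of folds of $g_\kappa$ that map to the graphs $c_{j,\kappa}$ over $|s|\leq4r$. Over $r\leq|s|\leq4r$, these disks restrict to annuli of folds of $f_{\kappa,0}$. By Lemma~\ref{lem:tube}(1), the images of the annuli are embedded and miss the image of the rest of the critical set.

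Since $a$ is small, the critical set of $f_{\kappa,a}$ lies close to that of $f_{\kappa,0}$, and the annuli of folds persist. Over $2r\leq|s|\leq3r$, their images are the images under $\phi$ of holomorphic graphs $c^a_{j,\kappa}$ close to $c_{j,\kappa}$. We assemble a closed curve $D(\kappa)\subset\CP^2$ from three pieces:
\begin{enumerate}
\item[(i)] the branch curve of $f_{\kappa,a}|_{\Omega_\kappa}$, with the parts of these annuli beyond $|s|=2r$ removed;
\item[(ii)] the images under $\phi$ of the graphs of $\beta c^a_{j,\kappa}+(1-\beta)c_{j,\kappa}$ over $2r\leq|s|\leq3r$, where $\beta(|s|)$ is a cutoff function equal to $1$ near $2r$ and to $0$ near $3r$;
\item[(iii)] the curve $\phi(\Delta_\kappa\cap\{|s|\geq3r\})$.
\end{enumerate}
These pieces fit together smoothly. By Lemma~\ref{lem:tube}(1) and the smallness of $a$, they meet only along their common boundary circles.

Piece (i) is a complex curve with nodes and cusps. Piece (ii) is embedded and $C^1$-close to a complex curve, so it is symplectic. Piece (iii) is covered by Lemma~\ref{lem:tube}(2). Each piece varies equisingularly with $\kappa$, since no singular point comes near the boundary circles. Hence $D(\kappa)$ is a symplectic isotopy from $D(0,1)$ to $D(1,1)$.

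It remains to identify these two curves. At $\kappa=(e,1)$ we have $Z_\kappa=X_e$, and $f_{\kappa,a}$ is defined on all of $X_e$ by three sections of $L_e^n$. By Proposition~\ref{prop:main} and Lemma~\ref{lem:tube}(1), the map $f_{\kappa,0}$ is generic along the part of its critical set that maps to $\phi(\Delta_e\cap\mathcal N)$. By stability, for $\theta\in[0,1]$ the nearby parts of the branch curves of $f_{\kappa,\theta a}$ form an equisingular family of complex curves.

Repeat the assembly above with (i) unchanged, with $c^{\theta a}_{j,\kappa}$ in place of $c_{j,\kappa}$ in (ii), and with the corresponding part of the branch curve of $f_{\kappa,\theta a}$ in place of (iii). This gives a symplectic isotopy from $D(e,1)$, at $\theta=0$, to the entire branch curve of $f_{\kappa,a}$, at $\theta=1$. In particular, $f_{\kappa,a}$ is generic on all of $X_e$, so its branch curve is the curve $D_n$ of $(X_e,L_e)$. Concatenating the three isotopies completes the proof.
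\end{proof}

\section{Symplectomorphisms and deformations of projective surfaces}\label{sec:symp}

We use two further results from the literature. The first is the high degree case of Chisini's conjecture.

\begin{theorem}[Kulikov, Nemirovski~\cite{Ku99,Ne}]\label{thm:chisini}
Two generic coverings of $\CP^2$ by smooth projective surfaces that have the same branch curve are isomorphic, provided one of them has degree at least $12$.
\end{theorem}

The second is that a covering $f:X\to\CP^2$ with these local models, branched over a symplectic curve, gives $X$ a symplectic form in the class $f^*[\omega_{FS}]$ that is canonical up to isotopy. It depends only on the symplectic isotopy class of the branch curve and on the monodromy, and it is a K\"ahler form when $f$ is holomorphic~\cite{Au00,AK00}.

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Assume (1), and choose $k_0$ so that Theorem~\ref{thm:don} applies to all $k\geq k_0$. For each prime $\pi\geq k_0$, apply Theorem~\ref{thm:support} to $L^\pi$ and $L'^\pi$. It shows that $D_k$ and $D'_k$ are symplectically isotopic for all but finitely many multiples $k$ of $\pi$. For any $k_1$, the set of exceptional $k$ therefore has upper density at most
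\[
\prod_{k_0\leq\pi\leq k_1}\left(1-\frac1\pi\right).
\]
This tends to zero as $k_1\to\infty$, which proves (2).

A set of density one contains arbitrarily large integers prime to any given integer. So (2) implies (3), by~\cite[Proposition 4.2]{KK03}.

Assume (3). The same proposition gives an isotopy of symplectic curves from $D_k$ to $D'_k$. It carries the monodromy of $X\to\CP^2$ to a monodromy for $D'_k$. By the Grauert--Remmert theorem, the associated covering is a generic covering by a smooth projective surface. Its degree is $k^2L^2\geq16$, so by Theorem~\ref{thm:chisini} it is $X'\to\CP^2$. We obtain a symplectomorphism from $X$ to $X'$ that matches the pullbacks of the hyperplane class, namely $kc_1(L)$ and $kc_1(L')$. Since $k$ is prime to the order of the torsion, it matches $c_1(L)$ and $c_1(L')$. This is (1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:def}]
Theorem~\ref{thm:main1} gives the isotopy, and we may assume $k\geq4$. Suppose that $D_k$ and $D'_k$ lie in one connected component of the space of curves with their degree and numbers of nodes and cusps. Then they are joined by a chain of equisingular families over disks. The monodromy of $X\to\CP^2$ extends along these families, and the associated coverings form smooth families of surfaces (compare~\cite{Wa}). So $X$ is deformation equivalent to a generic covering of degree at least $16$ branched over $D'_k$. By Theorem~\ref{thm:chisini} that covering is $X'$, a contradiction.
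\end{proof}

\section{Questions}\label{sec:questions}

Our isotopies exist in degrees that are large multiples of the degree of a pencil, and the required multiple comes from Runge approximation. This leaves two points open.

\begin{question}
If $(X,L)$ and $(X',L')$ are symplectomorphic, are $D_k$ and $D_k'$ symplectically isotopic for every sufficiently large $k$? What is the smallest $k$ for which this happens for the Horikawa surfaces with $K^2=16$?
\end{question}

Theorem~\ref{thm:main1} also suggests comparing symplectic isotopy with smooth isotopy.

\begin{question}
Are there complex curves with only nodes and cusps that are smoothly isotopic in $\CP^2$ but not symplectically isotopic?
\end{question}

Finally, Corollary~\ref{cor:def} shows that an arbitrary bridge trisection of a singular complex curve does not determine its deformation class. The singular hexagonal lattice diagrams proposed in~\cite{Zu} are far more special.

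\begin{question}
Can two complex curves with the same singular hexagonal lattice diagram fail to be equisingularly deformation equivalent?
\end{question}

\section{Appendix: General position}\label{sec:appendix}

\begin{proof}[Proof of Lemma~\ref{lem:disc}]
Openness is clear over smooth fibers. Near a node, write the fibers as $uv=\zeta$ and the function as $w=w(0)+\alpha u+\beta v+\cdots$, with $\alpha\beta\neq0$. For small $\zeta\neq0$, there are exactly two critical points near the node. They are nondegenerate, and their values $w(0)\pm2\sqrt{\alpha\beta\zeta}+O(\zeta)$ are distinct and close to $w(0)$. So openness holds there as well.

By (a), adding elements of $\E_{j-1}(n)$ changes the jet of $w$ arbitrarily along any subscheme of length at most $12$ away from the marked points.

Near a function with one pair of equal critical values, at points $z_1$ and $z_2$, the non-ordinary functions are cut out by the difference of these two values. Its derivative in the direction $h$ is $h(z_1)-h(z_2)$. Near a function with a double zero of $dw$ at $z_1$, they are cut out by the coefficient $\alpha$ in the normal form $z^3+\alpha z+\beta$. Its derivative in the direction $h$ is a nonzero multiple of $h'(z_1)$. Both derivatives are nonzero for suitable $h$, which proves (1).

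Any other non-ordinary function on a smooth fiber satisfies the conditions in one row of the following table.
\begin{center}
\begin{tabular}{lcc}
\hline
degeneration & points & linear conditions\\
\hline
triple zero of $dw$ & 1 & 3\\
two double zeros of $dw$ & 2 & 4\\
a double zero sharing its value with another zero & 2 & 4\\
a double zero and a separate pair of equal values & 3 & 5\\
three equal critical values & 3 & 5\\
two pairs of equal critical values & 4 & 6\\
\hline
\end{tabular}
\end{center}
The conditions are independent and outnumber the points by two, which proves (2). On a nodal fiber, each way of failing to be ordinary imposes one more independent condition than it has movable points. This proves (3).
\end{proof}

\begin{lemma}\label{lem:gp}
Let $h_{\kappa,a}$ be holomorphic maps between complex surfaces, depending piecewise smoothly on $\kappa$ in an interval and holomorphically on $a$ in an open subset of a finite-dimensional complex vector space. Suppose that either
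\begin{enumerate}
\item the map from $a$ to the 3-jets of $h_{\kappa,a}$ at any three points is a submersion, or
\item $h_{\kappa,a}=(p,w_a)$, where $p$ is a submersion to a curve and does not depend on $a$, and the map from $a$ to the 3-jets of $w_a$ at any three points of a fiber of $p$ is a submersion.
\end{enumerate}
Then for almost every $a$, the map $h_{\kappa,a}$ is generic for every $\kappa$.
\end{lemma}

\begin{proof}
In case (1), vanishing of the differential at a point is four conditions on two parameters. At any other point, and always in case (2), the map has the local form $(t,z)\mapsto(t,w(t,z))$. A critical point is then a fold or a cusp unless $w_z=w_{zz}=w_{zzz}=0$ or $w_z=w_{zz}=w_{zt}=0$. Each of these is three conditions on two parameters.

Two critical points with the same image, where the branches are tangent or one point is not a fold, give five conditions on four parameters in case (1), and four on three in case (2). Three critical points with the same image give seven conditions on six parameters in case (1), and five on four in case (2).

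In every instance there is at least one more complex condition than there are parameters. Allowing $\kappa$ to vary adds only one real dimension. Hence the bad values of $a$ are covered by countably many smooth images of manifolds of dimension less than that of the space of $a$, and they have measure zero.
\end{proof}

\end{document}
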